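\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\EN}{\mathbf{E}^N}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\simplex}{\mathcal{D}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\begin{document}

\title[From exclusion processes to cross-diffusion systems]{Hydrodynamic limit of multi-species exclusion processes to cross-diffusion systems with volume filling}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Cross-diffusion systems with volume filling are rigorously derived from exclusion processes with any number of species and species-dependent rates. The result covers the exchange model for thin films and, in two or more dimensions, pure size exclusion with unequal jump rates. The empirical densities converge to the positive classical solution of the limit system as long as this solution exists. For the two models just named, their limit points are weak solutions for all times. The limit system has a Boltzmann entropy structure. Its mobility matrix is shown to be smooth and to differ from the customary mean-field matrix unless all exchange rates coincide. The proof identifies the weak limit of the logarithmic gradient of the law of the process and concludes by a weak--strong uniqueness argument. Forbidden exchanges are controlled by a coercivity estimate with a loss of derivatives.
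\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Many cross-diffusion systems with volume filling are motivated by a lattice model. Each site holds at most one particle, and particles hop to vacant sites or trade places at rates that depend on their species. Models for thin-film deposition, ion transport, and crowded cell populations arise in this way \cite{BaEh18,BDPS10,SLH09}. The passage from the lattice to the differential equations is formal, since it treats neighboring sites as independent. It leaves open whether the particle densities follow a cross-diffusion system at all and, if so, which one.

A rigorous answer meets three obstacles. The particle currents are not discrete gradients. The dynamics degenerates in crowded regions if particles cannot pass each other. Finally, the expected limit is a fully coupled system with coefficients that are not explicit, and no uniqueness theorem for its weak solutions is available. Heitzinger and J\"ungel \cite{HeJu25} showed that weak--strong uniqueness follows from structural properties of the mobility matrix alone. This suggests a way around the third obstacle, although their hypotheses exclude the degeneracy of size exclusion. In this paper, we deal with all three obstacles and prove the hydrodynamic limit.

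\subsection{Setting}

Let $S=\{0,\ldots,n\}$. A configuration $\eta$ assigns a state $\eta_y\in S$ to each site $y$ of $(\Z/N\Z)^d$, where $0$ denotes a vacancy. A bond $b=\{y,z\}$ is a pair of nearest neighbors, and $\eta^b$ is the configuration with $\eta_y$ and $\eta_z$ exchanged. We study the Markov chain $\eta(t)$ with generator
\begin{align}\label{1.gen}
  L_Ng = N^2\sum_b c_b\na_b g, \quad\mbox{where }
  \na_b g(\eta) = g(\eta^b)-g(\eta).
\end{align}
The empirical densities on the torus $\T^d=(\R/\Z)^d$ are
\begin{align*}
  u_i^N(t,x) = \one\{\eta_y(t)=i\}\quad\mbox{for }x\in y/N+[0,1/N)^d,\ i\in S.
\end{align*}
The main example is $c_{\{y,z\}}(\eta)=a_{\eta_y\eta_z}$ with $a_{ij}=a_{ji}\ge 0$. The independence assumption then produces the mean-field equations
\begin{align}\label{1.mf}
  \pa_t u_i = \diver\bigg(\sum_{j=0}^n a_{ij}(u_j\na u_i-u_i\na u_j)\bigg),
  \quad i=0,\ldots,n.
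\end{align}
This is the thin-film model of \cite{BaEh18} if all $a_{ij}$ are positive. It is the size-exclusion model of \cite{BDPS10,SLH09} if $a_{i0}=d_i>0$ and $a_{ij}=0$ for distinct $i,j\ge 1$.

To write down the true limit, let $\simplex=\{\rho\in(0,1)^{n+1}:\sum_{i=0}^n\rho_i=1\}$ and $\X=S^{\Z^d}$. For $\rho\in\overline\simplex$, let $\nu_\rho$ be the product measure on $\X$ with marginals $\rho$, and $E_\rho$ its expectation. A function on $\X$ is {\em local} if it depends on finitely many sites. Translations act by $(\tau_y\eta)_z=\eta_{y+z}$ and $\tau_yF=F\circ\tau_y$. A {\em form} is a family $w=(w_b)$ of functions on $\X$ such that $w_{y+b}=\tau_yw_b$. We abbreviate $w_k=w_{\{0,e_k\}}$, $c_k=c_{\{0,e_k\}}$ and set
\begin{align*}
  \langle w,w'\rangle_\rho = \frac12\sum_{k=1}^d E_\rho[c_kw_kw_k'], \quad
  \|w\|_\rho^2 = \langle w,w\rangle_\rho.
\end{align*}
For $p=(p_0,\ldots,p_n)$ with $p_i\in\R^d$ and for local $F$, define the forms
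\begin{align*}
  (\ell_p)_b = \sum_{y\in\Z^d}\na_b(y\cdot p_{\eta_y}), \quad
  (\dd F)_b = \sum_{y\in\Z^d}\na_b\tau_yF.
\end{align*}
Both sums have finitely many nonzero terms. The limit system is
\begin{align}\label{1.eq}
  \pa_t u_i = \diver\bigg(\sum_{j=0}^n B_{ij}(u)\na\log u_j\bigg)
  \quad\mbox{in }\T^d,\ t>0,\ i=0,\ldots,n,
\end{align}
where the symmetric mobility matrix is defined by
\begin{align}\label{1.B}
  p:B(\rho)p := \sum_{i,j=0}^n B_{ij}(\rho)\,p_i\cdot p_j
  = \inf_{F\ \mathrm{local}}\|\ell_p+\dd F\|_\rho^2.
\end{align}
The infimum is a quadratic form in $p$. It has the stated shape because the rates will be invariant under reflections and permutations of the coordinates. The choice $F=0$ gives \eqref{1.mf}.

\subsection{State of the art}

Hydrodynamic limits of gradient systems follow from the entropy method \cite{GPV88} or the relative entropy method \cite{Yau91}. The non-gradient method, together with formulas of the type \eqref{1.B}, is due to Varadhan \cite{Var93} and Quastel \cite{Qua92}; see \cite[Chap.~7]{KiLa99}. It was applied to lattice gases with one species in \cite{FUY96,VaYa97} and made quantitative in \cite{FGW24}.

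The closest result to ours is \cite{Qua92}, where size exclusion is treated for two species with {\em equal} jump rates; see \cite{Eri21,QRV99} for more species and for drifts. Without drift, the total density then solves the heat equation, and the remaining equations are linear. For species-dependent rates, the spectral gap was estimated in \cite{NaSa11}, a model with only one conserved quantity was treated in \cite{Sas10}, and Varadhan's decomposition was proved for a class containing multi-species exchange dynamics in \cite{BaSa21}. Formal low-density expansions for unequal jump rates can be found in \cite{MJB23}. A coupled two-species system was derived from Brownian motions on the circle in \cite{Seo18}. To our knowledge, the hydrodynamic limit of \eqref{1.gen} with general species-dependent rates has not been established. Smoothness of transport coefficients is known for self-diffusion \cite{LOV01} and for nondegenerate one-species gases \cite{Ber02}.

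On the analytical side, global weak solutions to volume-filling systems with an entropy structure were constructed in \cite{BDPS10,Jue15}. General weak--strong uniqueness theorems were proved in \cite{GHJ26,HeJu25}. They require coercivity and Lipschitz bounds up to the boundary of the simplex, which we do not have for \eqref{1.B}.

\subsection{Key ideas}

Let $f$ be the law of $\eta(t)$. The entropy production bounds $W^N_b\approx N\na_b\log f$ in $L^2$. We take the weak limit $W$ of this quantity as seen from a macroscopic point, in the spirit of stochastic two-scale convergence \cite{BMW94}. The form $W$ is closed, since $W^N$ is nearly a gradient. It is orthogonal to all forms $\dd F$, since time is accelerated by $N^2$. These two properties force $W$ to be the minimizer in \eqref{1.B} for some $p$. Shifting a finite block of sites by one step then shows that $p=\na\log u$. This identifies the flux and the entropy production at once, and it needs neither a spectral gap nor exponential estimates.

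The degeneracy is handled as follows. A forbidden exchange can be carried out with the help of two vacancies, so a closed form $w$ has an extension $\widetilde w$ to all exchanges. Because of large regions without vacancies, we have no $L^2$ bound for $\widetilde w$. Such regions are rare, however, and functions supported on rare events have a high polynomial degree. If $\Lambda$ multiplies the component of degree $r$ by $1+r$, we obtain
\begin{align}\label{1.loss}
  \|\Lambda^{-3/4}\widetilde w_k\|_{L^2(\nu_\rho)} \le C\|w\|_\rho.
\end{align}
A commutator with the rates gains a full power of $\Lambda$, which exceeds the loss in \eqref{1.loss}. This yields both the structure of closed forms and the smoothness of $B$.

Finally, we compare the limit with a positive strong solution $v$, using the relative entropy computation of \cite{HeJu25}. We need it only where $u$ is close to $v$. Elsewhere, the entropy production controls all terms up to a constant, which is dominated by $|u-v|^2$.

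\subsection{Main results}

Let $\M$ be the set of measurable functions $U:\T^d\to\overline\simplex$ with the weak* topology of $L^\infty$. It is compact and metrizable. We write $(U,\phi)=\int_{\T^d}U\cdot\phi\,dx$ and
\begin{align*}
  h(\rho) = \sum_{i=0}^n\rho_i\log\rho_i, \quad
  H_N(t) = N^{-d}\sum_\eta f(t,\eta)\log f(t,\eta), \quad
  f(t,\eta)=\mathbb{P}(\eta(t)=\eta).
\end{align*}
Note that $-\log(n+1)\le H_N\le 0$. Our hypotheses are the following.

\begin{itemize}
\item[(H1)] Rates: The functions $c_b\ge 0$ are local, satisfy $c_b(\eta^b)=c_b(\eta)$, and the family $(c_b)$ is invariant under translations and under reflections and permutations of the coordinates. Where $\eta^b=\eta$, the rate is irrelevant, and we set $c_b(\eta)=1$.
\item[(H2)] Allowed exchanges: Either
\begin{itemize}
\item[(i)] $d\ge 1$ and $c_b>0$ everywhere, or
\item[(ii)] $d\ge 2$ and $c_b(\eta)>0$ whenever an endpoint of $b$ is vacant.
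\end{itemize}
We set $\kappa=0$ in case (i) and $\kappa=2$ otherwise.
\item[(H3)] Initial data: $u^N(0)\to u^0$ in probability in $\M$ for some $u^0\in\M$, and $\limsup_{N\to\infty}H_N(0)\le\int_{\T^d}h(u^0)dx$.
\end{itemize}

Hypothesis (H3) holds, for example, if the sites are initially independent and their laws are the cell averages of $u^0$. The restriction $d\ge 2$ in (ii) is natural, since size exclusion preserves the order of the particles in one dimension. For the result on weak solutions, we single out the two classical situations:
\begin{itemize}
\item[(H2)'] Either (i) holds, or (ii) holds and $c_b(\eta)=0$ whenever the endpoints of $b$ carry particles of two different species.
\end{itemize}

Suppose that $U\in\M$ satisfies $U_0^\kappa U_j\in H^1(\T^d)$ for all $j\in S$, where $U_0^\kappa:=1$ if $\kappa=0$. Then $U_0^\kappa\in H^1(\T^d)$ by summation, and we define
\begin{align}\label{1.log}
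  \na\log U_j = \frac{\na(U_0^\kappa U_j)}{U_0^\kappa U_j}
  - \frac{\na U_0^\kappa}{U_0^\kappa}\ \mbox{ on }\{U_0^\kappa U_j>0\}, \quad
  \na\log U_j = 0\ \mbox{ elsewhere}.
\end{align}

\begin{definition}[Weak solution]
A path $u\in C^0([0,T];\M)$ is a {\em weak solution} to \eqref{1.eq} if $u_0^\kappa u_j\in L^2(0,T;H^1(\T^d))$ for all $j$, the function $\na\log u:B(u)\na\log u$ is integrable, and for all $t\le T$ and $\phi\in C^1(\T^d;\R^{n+1})$,
\begin{align*}
  (u(t),\phi) - (u(0),\phi) = -\int_0^t\int_{\T^d}\na\phi:B(u)\na\log u\,dxds.
\end{align*}
\end{definition}

\begin{definition}[Strong solution]
A {\em positive strong solution} is a function $v\in C^1([0,T]\times\T^d;\simplex)$ that has continuous second space derivatives and solves \eqref{1.eq} pointwise.
\end{definition}

\begin{theorem}[Mobility matrix]\label{thm.B}
Let (H1)--(H2) hold. Then $B\in C^\infty(\simplex)$. For $\rho\in\simplex$, the matrix $B(\rho)$ is positive semidefinite, and its kernel is spanned by $(1,\ldots,1)$.
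\end{theorem}

After elimination of $u_0$, the diffusion matrix of \eqref{1.eq} is therefore a product of two smooth, symmetric, positive definite matrices. By the standard theory of normally elliptic systems \cite{Ama93,Lun95}, every smooth $u^0:\T^d\to\simplex$ generates a positive strong solution on some time interval, and this solution is global if $u^0$ is close to a constant in $\simplex$ in a sufficiently strong norm.

\begin{theorem}[Hydrodynamic limit]\label{thm.hl}
Let (H1)--(H3) hold, and let $v$ be a positive strong solution on $[0,T]$ with $v(0)=u^0$. Then, for every continuous $\phi$,
\begin{align*}
  \sup_{0\le t\le T}|(u^N(t)-v(t),\phi)|\to 0
  \quad\mbox{in probability as }N\to\infty.
\end{align*}
Moreover, for each $t\le T$, the relative entropy of the law of $\eta(t)$ with respect to the product measure with marginals $v(t,y/N)$ is $o(N^d)$.
\end{theorem}

\begin{theorem}[Limit points for all times]\label{thm.weak}
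Let (H1) and (H2)' hold, and let $T>0$ and the initial laws be arbitrary. Then the laws of $u^N$ are tight in the Skorokhod space $D([0,T];\M)$, and every limit point is concentrated on weak solutions to \eqref{1.eq}.
\end{theorem}

In particular, under (H1) and (H2)', system \eqref{1.eq} has a weak solution on $[0,T]$ for every $T>0$ and $u^0\in\M$. For the rates $a_{ij}$ and $n\ge 2$, the results read as follows (see Section \ref{sec.exam}):

\bigskip
\begin{center}
\renewcommand{\arraystretch}{1.1}
\begin{tabular}{|l|l|l|}
\hline
Lattice model & Hydrodynamic limit & Limit equals \eqref{1.mf} \\ \hline
Exchange, equal rates & classical & yes \\
Exchange, unequal rates & Theorems \ref{thm.hl} and \ref{thm.weak} & no \\
Size exclusion, equal rates & known \cite{Qua92,QRV99} & no \\
Size exclusion, unequal rates & Theorems \ref{thm.hl} and \ref{thm.weak} & no \\
Hopping with some exchanges & Theorem \ref{thm.hl} & no \\ \hline
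\end{tabular}
\end{center}

\bigskip
Beyond the lifespan of the strong solution, we obtain convergence only along subsequences, since we do not prove the uniqueness of weak solutions. We also obtain no rate of convergence.

Section \ref{sec.pre} contains the analysis of closed forms, from which Theorem \ref{thm.B} is deduced in Section \ref{sec.B}. The limit $N\to\infty$ is performed in Section \ref{sec.lim}, and Theorems \ref{thm.hl} and \ref{thm.weak} are proved in Section \ref{sec.proof}. Examples follow in Section \ref{sec.exam}, and external forces are added in Section \ref{sec.ext}. Appendix \ref{sec.app} provides a lower bound for the entropy.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}\label{sec.pre}

Hypotheses (H1)--(H2) are assumed from now on.

\subsection{Words and closed forms}

A {\em word} is a finite sequence of bonds $\gamma=(b_1,\ldots,b_l)$. It acts bijectively on $\X$ by $\eta^{(0)}=\eta$, $\eta^{(j)}=(\eta^{(j-1)})^{b_j}$, and $\gamma\eta=\eta^{(l)}$. It is {\em admissible} for $\eta$ if $c_{b_j}(\eta^{(j-1)})>0$ for all $j$. For a form $w$, we set
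\begin{align*}
  w_\gamma(\eta) = \sum_{j=1}^l w_{b_j}(\eta^{(j-1)}).
\end{align*}
Let $\mathcal{H}_\rho$ be the Hilbert space of forms with $\|w\|_\rho<\infty$, modulo null forms, and let $\mathcal{E}_\rho$ be the closure of $\{\dd F:F\mbox{ local}\}$. A form $w\in\mathcal{H}_\rho$ is {\em closed} if, for every word $\gamma$, we have $w_\gamma(\eta)=0$ for $\nu_\rho$-a.e.\ $\eta$ such that $\gamma$ is admissible and $\gamma\eta=\eta$. We denote by $w^p$ the orthogonal projection of $\ell_p$ onto $\mathcal{E}_\rho^\perp$. By \eqref{1.B},
\begin{align}\label{2.wp}
  \langle\ell_q,w^p\rangle_\rho = \langle w^q,w^p\rangle_\rho = q:B(\rho)p.
\end{align}

An indicator function $F=\one\{\eta_y=\xi_y\mbox{ for all }y\in Y\}$, with $Y$ finite, is called {\em mobile} if at least $\kappa$ of the states $\xi_y$ equal $0$. The following construction is classical; see \cite{Qua92}.

\begin{lemma}\label{lem.path}
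{\rm (a)} In case (ii) of (H2), let $b=\{0,e_k\}$ and $y\neq z$. There is a word $\gamma$ of length at most $C(1+|y|+|z|)$ that is admissible and satisfies $\gamma\eta=\eta^b$ for all $\eta$ with $\eta_y=\eta_z=0$.

{\rm (b)} For every mobile $F$ and every permutation of finitely many sites, there is a word that is admissible on $\{F=1\}$ and acts on this set as the given permutation.
\end{lemma}

\begin{proof}
(a) If $y\in b$ or $z\in b$, take $\gamma=(b)$. Otherwise, let $e\neq e_k$ be another coordinate vector. Move one of the two vacancies to $e$ along a path avoiding $b$, and then the other one to $e+e_k$ along a path avoiding $b\cup\{e\}$. This is possible since $d\ge 2$. Next, use the bonds $\{0,e\}$, $\{0,e_k\}$, $\{e,e+e_k\}$, $\{e_k,e+e_k\}$ in this order. This exchanges the states at $0$ and $e_k$ and leaves $e$ and $e+e_k$ vacant. Finally, run the first part backwards. Every step involves a vacancy.

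(b) Write the permutation as a product of nearest-neighbor transpositions. In case (i), this word is admissible. In case (ii), apply a translate of (a) to each factor.
\end{proof}

\subsection{Decomposition by degree}

Fix $\rho\in\overline\simplex$ with $\rho_0^\kappa>0$. In the rest of this section, constants depend on $\rho$ only through a lower bound for its nonzero components. Choose an orthonormal basis $\chi_0=1,\chi_1,\ldots,\chi_{n'}$ of $L^2(S,\rho)$. A {\em pattern} is a finitely supported map $\sigma:\Z^d\to\{0,\ldots,n'\}$, and its {\em degree} is the size of its support. The functions $\chi_\sigma(\eta)=\prod_y\chi_{\sigma_y}(\eta_y)$ form an orthonormal basis of $L^2(\nu_\rho)$. Let $\Pi_r$ be the projection onto degree $r$, and set
\begin{align*}
  \Lambda = \sum_{r\ge 0}(1+r)\Pi_r, \quad
  |g|_s = \|\Lambda^sg\|_{L^2(\nu_\rho)}, \quad
  |w|_s^2 = \sum_{k=1}^d|w_k|_s^2, \quad \theta=\frac34.
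\end{align*}
For $g\in L^1(\nu_\rho)$, the quantity $|g|_s\in[0,\infty]$ is defined through the coefficients $E_\rho[g\chi_\sigma]$. The projections $\Pi_r$ commute with exchanges and translations. As $c_k$ is local, there is $R$ such that
\begin{align}\label{2.band}
  \Pi_r c_k\Pi_{r'} = 0\quad\mbox{if }|r-r'|>R.
\end{align}
We use hypercontractivity on product spaces \cite[Chap.~10]{ODo14}: there is $K>1$, depending only on a lower bound for the nonzero $\rho_i$, such that $\|g\|_{L^4}\le K^l\|g\|_{L^2}$ for all $g$ of degree at most $l$. By duality, the part of degree at most $l$ of any $g\in L^2$ has $L^2$ norm at most $K^l\|g\|_{L^{4/3}}$. If $g$ vanishes outside an event $G$, H\"older's inequality therefore gives
\begin{align}\label{2.rare}
  |g|_{-\theta} \le \big(K^l\nu_\rho(G)^{1/4} + (1+l)^{-\theta}\big)\|g\|_{L^2}
  \quad\mbox{for all integers }l\ge 0.
\end{align}

\begin{lemma}[Coercivity with loss]\label{lem.loss}
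Let $w\in\mathcal{H}_\rho$ be closed. There is a form $\widetilde w$ with components in $L^1(\nu_\rho)$ such that $\widetilde w_b=w_b$ on $\{c_b>0\}$, $\widetilde w_\gamma=0$ a.e.\ for every word $\gamma$ that acts as the identity, and
\begin{align}\label{2.loss}
  |\widetilde w|_{-\theta} \le C\|w\|_\rho.
\end{align}
If $w=\ell_p+\dd F$ with local $F$, then $\widetilde w=\ell_p+\dd F$.
\end{lemma}

\begin{proof}
In case (i), take $\widetilde w=w$. In case (ii), almost every $\eta$ has two vacancies, and we set $\widetilde w_b(\eta)=w_\gamma(\eta)$ for an admissible word $\gamma$ leading from $\eta$ to $\eta^b$. Since $w$ is closed and admissible words can be reversed, this value does not depend on $\gamma$. All assertions except integrability and \eqref{2.loss} follow from this.

The rates take finitely many values, and $\nu_\rho$ is invariant under exchanges and translations. Hence, each term of $w_\gamma$, restricted to the set where $\gamma$ is admissible, has $L^2$ norm at most $C\|w\|_\rho$. Let $Q_j=[-2^j,2^j]^d\cap\Z^d$ for $j\ge 1$. Lemma \ref{lem.path}(a) yields
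\begin{align*}
  E_\rho\big[\widetilde w_k^2\,\one\{\eta_y=\eta_z=0\}\big]\le C4^j\|w\|_\rho^2
  \quad\mbox{for distinct }y,z\in Q_j.
\end{align*}
Let $G_j$ be the event that $j$ is the first index for which $Q_j$ contains at least $\max\{2,\rho_0|Q_j|/2\}$ vacancies. These events partition $\X$ up to a null set, and $\nu_\rho(G_j)\le C\exp(-c2^{jd})$ by Hoeffding's inequality. On $G_j$, at least a fixed fraction of all pairs in $Q_j$ is vacant. Averaging over the pairs, we find that
\begin{align*}
  \|\widetilde w_k\one_{G_j}\|_{L^2}\le C2^j\|w\|_\rho.
\end{align*}
Thus, $\sum_j\widetilde w_k\one_{G_j}$ converges in $L^1$. We apply \eqref{2.rare} with $l=\lfloor c'2^{jd}\rfloor$ and sufficiently small $c'>0$:
\begin{align*}
  |\widetilde w_k\one_{G_j}|_{-\theta}\le C2^{j(1-d\theta)}\|w\|_\rho.
\end{align*}
Since $d\theta\ge 3/2$, summation over $j$ proves \eqref{2.loss}.
\end{proof}

The next lemma is Varadhan's decomposition. Versions for several species were obtained in \cite{BaSa21,Eri21,Qua92} by means of spectral gap estimates. We derive it from \eqref{2.loss}; a Fourier argument related to Step 1 appears in \cite{Sav07}.

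\begin{lemma}[Closed forms]\label{lem.closed}
If $w\in\mathcal{H}_\rho$ is closed, then $w-\ell_p\in\mathcal{E}_\rho$ for some $p$.
\end{lemma}

\begin{proof}
{\em Step 1: Fixed degree.} Set $\widehat w_b(\sigma)=E_\rho[\widetilde w_b\chi_\sigma]$. Words act on patterns as they do on configurations, and
\begin{align*}
  E_\rho[\widetilde w_\gamma\chi_\sigma] = \sum_{j=1}^l\widehat w_{b_j}(\sigma^{(j-1)}).
\end{align*}
If $\gamma\sigma=\sigma$, this sum vanishes. Indeed, for some $m\ge 1$, the $m$-fold repetition of $\gamma$ acts as the identity, and the repetition multiplies the sum by $m$. Consequently, there is a function $\psi$ on patterns with $\widehat w_b(\sigma)=\psi(\sigma^b)-\psi(\sigma)$. Its increments are translation invariant. In degree zero, we obtain $\Pi_0\widetilde w=0$. In degree one, $\psi$ is an affine function of the position of the nonzero label, so $\Pi_1\widetilde w=\ell_p$ for some $p$.

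Let $r\ge 2$. We claim that $\Pi_r\widetilde w$ is a limit of forms $\dd F$ in the norm $|\cdot|_0$. Summing over translation classes $[\sigma]$ of patterns of degree $r$, we have
\begin{align}\label{2.energy}
  \sum_{[\sigma]}\sum_b|\psi(\sigma^b)-\psi(\sigma)|^2 = |\Pi_r\widetilde w|_0^2<\infty.
\end{align}
We treat each of the finitely many collections of $r$ nonzero labels separately. Then $\psi$ is a function of a tuple $\mathbf{y}=(y_1,\ldots,y_r)$ of distinct sites. Extend it to $(\Z^d)^r$ by $\psi(\mathbf{y}):=\psi(\pi\mathbf{y})$, where $\pi$ successively pushes each $y_i$ in direction $e_1$ until it differs from its predecessors. Two tuples of distinct sites at bounded distance are connected by a bounded number of exchanges. Hence, by \eqref{2.energy}, the discrete gradient of $\psi$ on $\Z^{dr}$ is invariant under diagonal translations and square summable on the quotient, which is isomorphic to $\Z^{d(r-1)}$.

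The increment $\psi(y_1+e_k,\ldots,y_r+e_k)-\psi(\mathbf{y})$ has zero gradient and is square summable on this infinite quotient, so it vanishes. Thus, $\psi$ itself is a function on $\Z^{d(r-1)}$ with gradient in $\ell^2$. Such a gradient is an $\ell^2$ limit of gradients of finitely supported functions $\psi_m$, because the Fourier transform shows that a curl-free and divergence-free $\ell^2$ field is zero. Restrict $\psi_m$ to distinct tuples and average over permutations of equal labels. At most $2dr$ exchanges alter a given tuple, and each moves it by a bounded distance. Therefore, the sum in \eqref{2.energy} with $\psi-\psi_m$ in place of $\psi$ tends to zero. Let $F_m=\sum_{[\sigma]}\psi_m(\sigma)\chi_\sigma$, with one representative per class. The coefficients of $(\dd F_m)_b$ are $\psi_m(\sigma^b)-\psi_m(\sigma)$, and the claim follows.

{\em Step 2: Summation over the degrees.} For $0<\eps<1$, let $T_\eps=\sum_r e^{-\eps r}\Pi_r$. The series for $T_\eps\widetilde w$ converges in $|\cdot|_0$ by \eqref{2.loss}. Step 1 shows that $T_\eps\widetilde w-e^{-\eps}\ell_p\in\mathcal{E}_\rho$. By \eqref{2.band} and $c_k\widetilde w_k=c_kw_k$,
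\begin{align*}
  \|c_kT_\eps\widetilde w_k - T_\eps(c_kw_k)\|_{L^2}
  \le C\sup_{r\ge 0}\big(\eps e^{-\eps r}(1+r)^\theta\big)|\widetilde w|_{-\theta}
  \le C\eps^{1-\theta}\|w\|_\rho.
\end{align*}
As $T_\eps(c_kw_k)\to c_kw_k$ in $L^2$, we conclude that $T_\eps\widetilde w\to w$ in $\mathcal{H}_\rho$ as $\eps\to 0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm.B}}\label{sec.B}

Exchanges conserve the number of particles of each species, so $\Pi_1\dd F=\dd\Pi_1F=0$, while $\ell_p$ has degree one. Lemma \ref{lem.loss} gives $\|\ell_p+\dd F\|_\rho\ge c|\ell_p|_0$. Taking $F=0$ for the upper bound, we obtain
\begin{align}\label{3.coerc}
  c\sum_{i=0}^n\rho_i|p_i-\bar p|^2 \le p:B(\rho)p
  \le C\sum_{i=0}^n\rho_i|p_i-\bar p|^2, \quad \bar p=\sum_{i=0}^n\rho_ip_i.
\end{align}
Here, $c>0$ is uniform on compact subsets of $\simplex$, and the upper bound holds uniformly on $\overline\simplex$. This identifies the kernel.

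For the smoothness, fix $p$ and let $\rho$ vary in a compact subset of $\simplex$. By the Gram--Schmidt process, we can choose the basis $(\chi_\alpha)$ smoothly in $\rho$. We identify functions with their coefficient sequences. Then the scalar product $(\cdot,\cdot)_0$ associated with $|\cdot|_0$, the operator $\Lambda$, and the finite-dimensional spaces
\begin{align*}
  V_L = \{\dd F: F\mbox{ depends only on the sites in }[-L,L]^d\}
\end{align*}
are independent of $\rho$, and $\Lambda^sV_L=V_L$. We have $\langle w,w'\rangle_\rho=(A(\rho)w,w')_0$ for a symmetric operator $A(\rho)$. On each component, $A(\rho)$ is the tensor product of a finite matrix, which is smooth in $\rho$, with the identity. It changes the degree by at most $R$, and so do its derivatives with respect to $\rho$. In particular, these operators are bounded in every norm $|\cdot|_s$.

\begin{lemma}\label{lem.reg}
Let $z\in V_L$ satisfy $(Az-g,z')_0=0$ for all $z'\in V_L$. Then, for every $s\ge 0$, we have $|z|_{s-\theta}\le C_s|g|_{s+\theta}$ with $C_s$ independent of $L$.
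\end{lemma}

\begin{proof}
With $\lambda_r=(1+r)^s$, the symmetry of $A$ gives
\begin{align*}
  (A\Lambda^sz,\Lambda^sz)_0 - (Az,\Lambda^{2s}z)_0
  = -\frac12\sum_{|r-r'|\le R}(\lambda_r-\lambda_{r'})^2(A\Pi_rz,\Pi_{r'}z)_0
  \le C|z|_{s-1}^2.
\end{align*}
We apply \eqref{2.loss} to $\Lambda^sz\in V_L$ and choose $z'=\Lambda^{2s}z$:
\begin{align*}
  |z|_{s-\theta}^2 \le C(A\Lambda^sz,\Lambda^sz)_0
  \le C|g|_{s+\theta}|z|_{s-\theta} + C|z|_{s-1}^2.
\end{align*}
For $s=0$, the last term is absent, and the claim follows. For $s>0$, we use this case together with $|z|_{s-1}\le\eps|z|_{s-\theta}+C(\eps)|z|_{-\theta}$, which holds since $\theta<1$.
\end{proof}

By \eqref{2.loss}, $A$ is positive definite on $V_L$. The coefficients of $\ell_p$ are smooth in $\rho$. Thus, the minimizer $z_L\in V_L$ of $\|\ell_p+z\|_\rho^2$ is unique and smooth in $\rho$. Set $w_L=\ell_p+z_L$ and differentiate the identity $(Aw_L,z')_0=0$:
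\begin{align*}
  (A\pa^\alpha z_L,z')_0 = -\bigg(A\pa^\alpha\ell_p
  + \sum_{\beta<\alpha}\binom{\alpha}{\beta}\pa^{\alpha-\beta}A\,\pa^\beta w_L,\ z'\bigg)_0
  \quad\mbox{for }z'\in V_L.
\end{align*}
Lemma \ref{lem.reg} and induction over $|\alpha|$ show that each norm $|\pa^\alpha w_L|_s$ is bounded uniformly in $L$. The same is then true for every derivative of $\rho\mapsto(Aw_L,w_L)_0$. These functions decrease to $p:B(\rho)p$ as $L\to\infty$, so the limit is smooth by the Arzel\`a--Ascoli theorem. Theorem \ref{thm.B} is proved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The limit $N\to\infty$}\label{sec.lim}

In this section, the initial laws are arbitrary.

\subsection{Entropy production and compactness}

We define
\begin{align*}
  W_b^N = N\frac{\na_bf}{\bar f_b}\ \mbox{ on }\{c_b\bar f_b>0\}, \quad\mbox{where }
  \bar f_b(t,\eta)=\frac12\big(f(t,\eta)+f(t,\eta^b)\big),
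\end{align*}
and $W_b^N=0$ elsewhere. We write $\E[g]=\sum_\eta g f$ for the expectation at time $t$.

\begin{lemma}
For every function $g(t,\eta)$ that is $C^1$ in time,
\begin{align}\label{4.evol}
  \frac{d}{dt}\E[g] = \E[\pa_tg] - \frac{N}{2}\sum_b\E[c_bW_b^N\na_bg].
\end{align}
If $g=0$ on $\{c_b=0\}$, then
\begin{align}\label{4.ibp}
  \big|N\E[\na_bg]-\E[gW_b^N]\big| \le \frac{1}{2N}\|g\|_\infty\E[(W_b^N)^2].
\end{align}
Furthermore,
\begin{align}\label{4.ent}
  H_N(t) + \frac{1}{2N^d}\int_0^t\sum_b\E[c_b(W_b^N)^2]ds \le H_N(0).
\end{align}
\end{lemma}

\begin{proof}
A function that is invariant under $\eta\mapsto\eta^b$ has the same sum against $f$ and against $\bar f_b$. This applies to $(W_b^N)^2$ and $c_bW_b^N\na_bg$. Thus, \eqref{4.evol} follows from $\sum_\eta fc_b\na_bg=-\frac12\sum_\eta c_b\na_bf\na_bg$. For \eqref{4.ibp}, we use
\begin{align*}
  N\E[\na_bg] = N\sum_\eta g\na_bf = \sum_\eta gW_b^N\bar f_b
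  = \E[gW_b^N] + \frac{1}{2N}\sum_\eta g(W_b^N)^2\bar f_b.
\end{align*}
For $t>0$, the support of $f$ is a fixed union of communicating classes, on which we may take $g=\log f$ in \eqref{4.evol}. We have $\E[\pa_t\log f]=0$. Where $c_b>0$, the quantity $N\na_b\log f=2N\operatorname{artanh}(W_b^N/(2N))$ has the sign of $W_b^N$ and at least its modulus. This gives \eqref{4.ent}.
\end{proof}

Since $H_N$ is bounded, \eqref{4.ent} implies, uniformly in $N$ and in the initial law,
\begin{align}\label{4.L2}
  N^{-d}\int_0^T\sum_b\E[(W_b^N)^2]dt \le C.
\end{align}
For $\phi\in C^1$, an exchange alters $(u^N,\phi)$ by $O(N^{-d-1})$. Start the process in a deterministic configuration and take $g=(u^N-u^N(0),\phi)^2$ in \eqref{4.evol}. By \eqref{4.L2} and the Cauchy--Schwarz inequality,
\begin{align*}
  \E\big[(u^N(\delta)-u^N(0),\phi)^2\big]\le C(\phi)\sqrt\delta,
\end{align*}
uniformly in $N$ and in the starting point. By the strong Markov property, the same bound holds for increments after any bounded stopping time. As $\M$ is compact, Aldous' criterion \cite[Chap.~4]{KiLa99} shows that $(u^N)$ is tight in $D([0,T];\M)$. We pass to a subsequence that converges in law to a process $u$. Its paths are continuous, since the jumps of $u^N$ tend to zero.

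Let $Z=[0,T]\times\M\times\T^d$, with points $\zeta=(t,U,x)$, and let $d\zeta$ be the measure given by $\int_Z\Psi d\zeta=\E\int_0^T\int_{\T^d}\Psi(t,u(t),x)dxdt$. A {\em test function} $\Psi$ is a smooth function of $t$, $x$, and finitely many numbers $(U,\phi)$ with smooth $\phi$. Test functions are dense in $C^0(Z)$. We regard configurations on the discrete torus as periodic elements of $\X$ and set, for $\Theta\in C^0(Z\times\X)$,
\begin{align*}
  \EN[\Theta] = \int_0^T N^{-d}\sum_y\E\big[\Theta(t,u^N(t),y/N,\tau_y\eta(t))\big]dt.
\end{align*}
For a bond $b$ of $\Z^d$, we define $\EN[\Theta W_b^N]$ in the same way, with the additional factor $W_{y+b}^N$ in the expectation. By compactness of $Z\times\X$, estimate \eqref{4.L2}, and the Riesz representation theorem, there are probability measures $\mu_\zeta$ on $\X$ and functions $W_b\in L^2(\mu_\zeta\,d\zeta)$ such that, for a further subsequence,
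\begin{align}\label{4.conv}
  \EN[\Theta]\to\int_Z\mu_\zeta(\Theta)d\zeta, \quad
  \EN[\Theta W_b^N]\to\int_Z\mu_\zeta(\Theta W_b)d\zeta.
\end{align}
By \eqref{4.L2}, these limits persist if time is restricted to a subinterval. Shifting the summation index $y$ shows that, for a.e.\ $\zeta$, the measure $\mu_\zeta$ is translation invariant and $W=(W_b)$ is a form. Like $W_b^N$, the function $W_b$ vanishes where $c_b=0$ or $\eta^b=\eta$.

\subsection{Identification of the limit}

In the following, countably many words, local functions, and test functions suffice, so the exceptional null sets in $Z$ can be chosen once and for all.

\begin{lemma}\label{lem.word}
Let $\Psi$ be a test function and $\gamma$ a word. Let $|g|\le 1$, and suppose that $\gamma$ is admissible on $\{g\neq 0\}$. If $g$ depends only on the sites in $[-N/3,N/3]^d$, then
\begin{align}\label{4.word1}
  \big|\EN[\Psi(g\circ\gamma^{-1}-g)]\big|\le C(\Psi,\gamma)/N.
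\end{align}
If $g$ is a fixed local function, then $\mu_\zeta(g\circ\gamma^{-1})=\mu_\zeta(g)$ for a.e.\ $\zeta$, and
\begin{align}\label{4.word2}
  N\EN[\Psi(g\circ\gamma^{-1}-g)]\to\int_Z\Psi\mu_\zeta(gW_\gamma)d\zeta.
\end{align}
\end{lemma}

\begin{proof}
Define $g_j$ by $g_j(\eta^{(j)})=g(\eta)$. Then $g\circ\gamma^{-1}-g=\sum_{j=1}^l\na_{b_j}g_{j-1}$, and $g_{j-1}$ vanishes where $c_{b_j}=0$. An exchange alters $\Psi$ by $O(N^{-d-1})$. Hence, \eqref{4.ibp} and \eqref{4.L2} give
\begin{align*}
  N\EN[\Psi(g\circ\gamma^{-1}-g)] = \sum_{j=1}^l\EN[\Psi g_{j-1}W_{b_j}^N]+O(N^{-1}).
\end{align*}
This proves \eqref{4.word1} and, in the limit, the invariance of $\mu_\zeta$ under admissible words. Passing to the limit on the right-hand side and using this invariance to change variables in each term, we obtain \eqref{4.word2}.
\end{proof}

\begin{lemma}[Local equilibrium]\label{lem.le}
For a.e.\ $\zeta=(t,U,x)$, the following holds. If $U_0(x)^\kappa>0$, then $\mu_\zeta=\nu_{U(x)}$. Otherwise, $\mu_\zeta$-a.e.\ configuration has no vacancy.
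\end{lemma}

\begin{proof}
The definition of $u^N$ implies $\mu_\zeta(\eta_y=i)=U_i(x)$ for all $y$ and $i$. This gives the second assertion. Let $F$ be mobile, with set of sites $Y$. We claim that
\begin{align}\label{4.fact}
  \mu_\zeta(F\,\one\{\eta_z=i\}) = \mu_\zeta(F)U_i(x)\quad\mbox{for }z\notin Y.
\end{align}
By Lemma \ref{lem.path}(b), there are words $\gamma_k$, admissible on $\{F=1\}$, such that $F\circ\gamma_k^{-1}=\tau_{e_k}F$. Choose $R_0$ so large that $Y$ and these words lie in $(-R_0,R_0)^d$. Let $0<\eps<1/4$, and set $\alpha_N(z)=\EN[\Psi F\one\{\eta_z=i\}]$ for $z\in[R_0,\eps N]^d$. Shifting the summation index and then using \eqref{4.word1}, we find, uniformly in $z$,
\begin{align*}
  \alpha_N(z) = \EN[\Psi(\tau_{e_k}F)\one\{\eta_{z+e_k}=i\}] + O(N^{-1})
  = \alpha_N(z+e_k)+O(N^{-1}).
\end{align*}
Thus, the value of $\alpha_N$ at $z^*=(R_0,\ldots,R_0)$ differs from its average over $[R_0,\eps N]^d$ by at most $C\eps$. The limit $N\to\infty$ yields
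\begin{align*}
  \bigg|\int_Z\Psi\bigg(\mu_\zeta(F\one\{\eta_{z^*}=i\})
  - \mu_\zeta(F)\,\eps^{-d}\int_{x+[0,\eps]^d}U_i\,dx'\bigg)d\zeta\bigg|\le C\eps.
\end{align*}
Letting $\eps\to 0$, we obtain \eqref{4.fact} for $z=z^*$. By Lemmas \ref{lem.path}(b) and \ref{lem.word}, the left-hand side of \eqref{4.fact} does not depend on $z\notin Y$, and the claim is proved.

If $\kappa=0$, induction over $|Y|$ shows that $\mu_\zeta=\nu_{U(x)}$. Let $\kappa=2$ and $U_0(x)>0$. The number $\alpha=\mu_\zeta(\eta_y=\eta_z=0)/U_0(x)^2$ does not depend on $y\neq z$, again by Lemmas \ref{lem.path}(b) and \ref{lem.word}. By \eqref{4.fact}, we have $\mu_\zeta=\alpha\nu_{U(x)}$ on the set of configurations with at least two vacancies. On its complement, the events $\{\eta_y=0\}$ are disjoint. Hence, $U_0(x)=\mu_\zeta(\eta_y=0)\to\alpha U_0(x)$ as $|y|\to\infty$. We infer that $\alpha=1$ and $\mu_\zeta=\nu_{U(x)}$.
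\end{proof}

We introduce the entropy production $I(\zeta)\ge 0$ and the flux $J(\zeta)\in\R^{(n+1)\times d}$ by
\begin{align*}
  I = \frac12\sum_{k=1}^d\mu_\zeta(c_kW_k^2), \quad
  q:J = \frac12\sum_{k=1}^d\mu_\zeta\big(c_kW_k(\ell_q)_k\big)\quad\mbox{for all }q.
\end{align*}
Then $I\in L^1(d\zeta)$ and $|J|^2\le CI$.

\begin{lemma}[Flux and entropy production]\label{lem.flux}
Almost surely, $u_0^\kappa u_j\in L^2(0,T;H^1(\T^d))$ for all $j$. For a.e.\ $\zeta$ with $U_0(x)^\kappa>0$, we have at the point $x$
\begin{align}\label{4.IJ}
  J = B(U)\na\log U, \quad I = \na\log U:B(U)\na\log U.
\end{align}
Under (H2)', these identities hold for a.e.\ $\zeta$.
\end{lemma}

\begin{proof}
{\em Step 1: $W$ is closed.} Let $g$ be local and supported on the set where $\gamma$ is admissible and $\gamma\eta=\eta$. Then $g\circ\gamma^{-1}=g$, and \eqref{4.word2} gives $\mu_\zeta(gW_\gamma)=0$. Therefore, $W_\gamma=0$ holds $\mu_\zeta$-a.e.\ on this set.

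{\em Step 2: $W$ is orthogonal to $\dd F$.} Let $F$ be local and
\begin{align*}
  g = N^{-d-1}\sum_y\Psi(t,u^N,y/N)\tau_yF.
\end{align*}
Then $|g|+|\pa_tg|\le C/N$ and, for $b=\{y,y+e_k\}$,
\begin{align*}
  \na_bg = N^{-d-1}\big(\Psi(t,u^N,y/N)\tau_y(\dd F)_k + O(N^{-1})\big).
\end{align*}
We integrate \eqref{4.evol} over $(0,T)$ and pass to the limit. This shows that $\sum_k\mu_\zeta(c_kW_k(\dd F)_k)=0$ for a.e.\ $\zeta$.

Write $\rho=U(x)$. Steps 1 and 2 and Lemmas \ref{lem.closed} and \ref{lem.le} imply that, for a.e.\ $\zeta$ with $\rho_0^\kappa>0$, we have $W=w^p$ for some $p$. Adding the same vector to all $p_i$, we may assume that $\sum_i\rho_ip_i=0$.

{\em Step 3: Identification of $p$.} Let $F=\one\{\eta_y=\xi_y\mbox{ for all }y\in Y\}$ be mobile, and let $\gamma$ be admissible on $\{F=1\}$ with $F\circ\gamma^{-1}=\tau_{e_k}F$. Summation by parts gives
\begin{align*}
  N\EN[\Psi(\tau_{e_k}F-F)]\to-\int_Z\pa_{x_k}\Psi\,\mu_\zeta(F)d\zeta.
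\end{align*}
In both cases of Lemma \ref{lem.le}, we have $\mu_\zeta(F)=\prod_{y\in Y}U_{\xi_y}(x)$. We deduce from \eqref{4.word2} that, for a.e.\ $(t,U)$,
\begin{align}\label{4.grad}
  \pa_{x_k}\prod_{y\in Y}U_{\xi_y} = \mu_\zeta(FW_\gamma)
\end{align}
in the sense of distributions on $\T^d$. The right-hand side is bounded by $C\sqrt I$, which proves the regularity statement.

To evaluate it, consider first $w=\ell_p+\dd G$ with local $G$. Then $w_\gamma=V\circ\gamma-V$, where $V=\sum_z(z\cdot p_{\eta_z}+\tau_zG)$ and $z$ runs over any sufficiently large cube. By the invariance of $\nu_\rho$ under permutations and translations,
\begin{align*}
  E_\rho[Fw_\gamma] = \operatorname{Cov}_\rho(\tau_{e_k}F-F,V)
  = \sum_z\operatorname{Cov}_\rho(F,e_k\cdot p_{\eta_z})
  = E_\rho[F]\sum_{y\in Y}e_k\cdot p_{\xi_y},
\end{align*}
since the terms involving $G$ telescope. The left-hand side is continuous in $w\in\mathcal{H}_\rho$, so the result also holds for $w=w^p$. Thus, \eqref{4.grad} becomes
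\begin{align*}
  \na\prod_{y\in Y}U_{\xi_y} = \bigg(\prod_{y\in Y}U_{\xi_y}\bigg)\sum_{y\in Y}p_{\xi_y}.
\end{align*}
Applied to the products $U_0^\kappa U_j$ and $U_0^\kappa$, this gives $p_j=\na\log U_j$ whenever $\rho_j>0$; see \eqref{1.log}. The other components of $p$ do not affect $\ell_p$ as an element of $\mathcal{H}_\rho$. Now \eqref{4.IJ} follows from \eqref{2.wp}.

Finally, let (H2)' hold and $U_0(x)^\kappa=0$. In a configuration without vacancies, every bond satisfies $c_b=0$ or $\eta^b=\eta$. Hence $W=0$, and all terms in \eqref{4.IJ} vanish.
\end{proof}

In the remaining formulas, $I$ and $J$ are evaluated at $(s,u(s),x)$.

\begin{lemma}[Balance laws]
Let $\phi\in C^1([0,T]\times\T^d;\R^{n+1})$, $\beta\in C^2(\R)$, and $Y_t=(u(t),\phi(t))$. Then, for all $t\le T$,
\begin{align}\label{4.bal}
  & \E[\beta(Y_t)-\beta(Y_0)] = \E\int_0^t\beta'(Y_s)\int_{\T^d}
  (u\cdot\pa_s\phi-\na\phi:J)dxds, \\
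  & \limsup_{N\to\infty}H_N(t) + \E\int_0^t\int_{\T^d}I\,dxds
  \le \limsup_{N\to\infty}H_N(0). \label{4.ei}
\end{align}
\end{lemma}

\begin{proof}
For $g=\beta((u^N,\phi))$ and $b=\{y,y+e_k\}$, we have uniformly
\begin{align*}
  \na_bg = N^{-d-1}\big(\beta'((u^N,\phi))\,\tau_y(\ell_{\na\phi(t,y/N)})_k+o(1)\big).
\end{align*}
Then \eqref{4.bal} follows from \eqref{4.evol}, \eqref{4.L2}, and \eqref{4.conv}. For \eqref{4.ei}, we insert $(W_k^N)^2\ge 2\Theta_kW_k^N-\Theta_k^2$ with continuous $\Theta_k$ into \eqref{4.ent}, pass to the limit, and let $\Theta_k\to W_k$ in $L^2(\mu_\zeta\,d\zeta)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proofs of Theorems \ref{thm.hl} and \ref{thm.weak}}\label{sec.proof}

\subsection{Proof of Theorem \ref{thm.hl}}

Let $u$ be any limit point as in Section \ref{sec.lim}. By (H3), $u(0)=u^0$ almost surely. We set $p=\na\log u$, $q=\na\log v$, and
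\begin{align*}
  H(u|v) = \int_{\T^d}(h(u)-u\cdot\log v)dx \ge \frac12\int_{\T^d}|u-v|^2dx,
\end{align*}
where we used Pinsker's inequality. Logarithms and quotients of vectors are taken componentwise. We combine \eqref{4.ei}, Hypothesis (H3), Lemma \ref{lem.app}, and \eqref{4.bal} with $\phi=\log v$ and $\beta(Y)=Y$:
\begin{align*}
  \E H(u(t)|v(t)) \le \E\int_0^t\int_{\T^d}
  \Big(-I + q:J - \frac{u}{v}\cdot\pa_sv\Big)dxds.
\end{align*}

We cannot integrate by parts in the last term, since $u$ need not belong to $H^1$. Choose $\delta>0$ and $\omega\in C_c^\infty(\simplex)$ such that $\omega=1$ at all points of $\overline\simplex$ within distance $2\delta$ of the range of $v$. Set $\widetilde u=\omega(u)u$. This is a $C^1$ function of the vector $u_0^\kappa u$, so $\widetilde u\in L^2(0,T;H^1(\T^d))$. Where $u\in\simplex$, the chain rule applies with $\na u_i=u_ip_i$ and $\sum_iu_ip_i=0$. Where $u\notin\operatorname{supp}\omega$, we have $\na\widetilde u=0$. By \eqref{3.coerc} and \eqref{4.IJ},
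\begin{align}\label{5.tilde}
  |\na\widetilde u|^2\le CI, \quad |u-\widetilde u|\le C|u-v|^2.
\end{align}
We replace $u$ by $\widetilde u$ in the term containing $\pa_sv$ and insert the equation for $v$:
\begin{align}\label{5.rei}
  & \E H(u(t)|v(t)) \le \E\int_0^t\int_{\T^d}\big(\mathcal{R}+C|u-v|^2\big)dxds,
  \quad\mbox{where} \\
  & \mathcal{R} = -I + q:J + \na\frac{\widetilde u}{v}:B(v)q. \nonumber
\end{align}

We claim that $\mathcal{R}\le C|u-v|^2$. On $\{|u-v|>\delta\}$, the bounds $|J|^2\le CI$ and \eqref{5.tilde} give
\begin{align*}
  \mathcal{R}\le -I+C\sqrt I+C\le C\le C\delta^{-2}|u-v|^2.
\end{align*}
On $\{|u-v|\le\delta\}$, identities \eqref{4.IJ} hold and $\na(\widetilde u_i/v_i)=(u_i/v_i)(p_i-q_i)$. We arrive at the expression found in \cite{HeJu25}:
\begin{align}\label{5.R}
  \mathcal{R} = -(p-q):B(u)(p-q)
  - \sum_{i,j=0}^n\bigg(\frac{B_{ij}(u)}{u_i}-\frac{B_{ij}(v)}{v_i}\bigg)
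  u_i\,q_j\cdot(p_i-q_i).
\end{align}
Here, $u$ and $v$ lie in a fixed compact subset of $\simplex$. Since $\sum_iu_i(p_i-q_i)=-\sum_i(u_i-v_i)q_i$, estimate \eqref{3.coerc} bounds the first term by $-c|p-q|^2+C|u-v|^2$. By Theorem \ref{thm.B}, the second term is at most $C|u-v||p-q|$. Young's inequality proves the claim.

Gronwall's lemma now shows that $\E H(u(t)|v(t))=0$ for all $t\le T$. As the paths are continuous, $u=v$ almost surely. All limit points coincide with the continuous deterministic path $v$, so the whole sequence converges in probability, uniformly in time.

Finally, $I=q:B(v)q$, and $\frac{d}{dt}\int h(v)dx=-\int q:B(v)q\,dx$. Therefore, \eqref{4.ei}, (H3), and Lemma \ref{lem.app} imply that $H_N(t)\to\int h(v(t))dx$, first along subsequences and then for the whole sequence. The relative entropy in the theorem, divided by $N^d$, equals $H_N(t)-\E[(u^N(t),\log v(t))]+o(1)$, and this tends to zero. \qed

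\subsection{Proof of Theorem \ref{thm.weak}}

Tightness was proved in Section \ref{sec.lim}, and the regularity and integrability of a limit point $u$ follow from Lemma \ref{lem.flux}. For $\phi\in C^1(\T^d;\R^{n+1})$, we set
\begin{align*}
  Y_t = (u(t),\phi), \quad
  K_t = -\int_{\T^d}\na\phi:B(u(t))\na\log u(t)dx, \quad
  X_t = Y_t-Y_0-\int_0^tK_sds.
\end{align*}
The process $X$ is continuous, square integrable, and adapted to the filtration of $u$. By \eqref{4.IJ} and \eqref{4.bal}, we have $\E[X_t]=0$.

This conclusion holds for every sequence of initial laws. Let $s<t$, and let $\Phi>0$ be a continuous function of the values of the path at finitely many times in $[0,s]$. Multiply the law of the particle process by $\Phi(u^N)/\E[\Phi(u^N)]$. By the Markov property, the resulting process is again governed by $L_N$ after time $s$. Its empirical densities converge in law to $u$, weighted by $\Phi(u)/\E[\Phi(u)]$. Taking $s$ as the initial time, we obtain $\E[\Phi(u)(X_t-X_s)]=0$. Thus, $X$ is a martingale, and It\^o's formula gives
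\begin{align*}
  \E[Y_t^2-Y_0^2] = 2\,\E\int_0^tY_sK_sds + \E[X_t^2].
\end{align*}
Comparison with \eqref{4.bal} for $\beta(Y)=Y^2$ shows that $X=0$. A countable dense set of functions $\phi$ completes the proof. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Examples}\label{sec.exam}

Let $c_{\{y,z\}}(\eta)=a_{\eta_y\eta_z}$ satisfy (H2). The mobility matrix $B^{\rm mf}$ of \eqref{1.mf} is given by
\begin{align*}
  p:B^{\rm mf}(\rho)p = \|\ell_p\|_\rho^2
  = \frac12\sum_{i,j=0}^na_{ij}\rho_i\rho_j|p_i-p_j|^2.
\end{align*}

\subsection{The mean-field closure}

Clearly, $B\le B^{\rm mf}$. Equality amounts to the familiar gradient condition, which is very restrictive here.

\begin{proposition}\label{prop.mf}
Let $\rho\in\simplex$. Then $B(\rho)=B^{\rm mf}(\rho)$ if and only if all rates $a_{ij}$ with $i\neq j$ coincide.
\end{proposition}

\begin{proof}
Equality holds if and only if $\langle\ell_p,\dd F\rangle_\rho=0$ for all $p$ and $F$. If the rates coincide, then $c_k(\ell_p)_k$ has degree one, and the condition follows from $\Pi_1\dd F=0$.

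Conversely, fix $l\in S$ and take $p_i=\delta_{il}e_1$. The function $g=c_1(\ell_p)_1$ depends only on $(\eta_0,\eta_{e_1})$ and changes sign when these states are exchanged. For $F=\Pi_2g$, we obtain
\begin{align*}
  0 = \langle\ell_p,\dd F\rangle_\rho = -\sum_yE_\rho[g\,\tau_yF] = -E_\rho[F^2].
\end{align*}
Hence, $g$ has degree one, which means that $a_{ij}(\delta_{il}-\delta_{jl})=\lambda_i-\lambda_j$ for some $\lambda\in\R^{n+1}$. The numbers $\lambda_j$ with $j\neq l$ are then equal, so $a_{lj}$ does not depend on $j\neq l$. Since $l$ is arbitrary and $(a_{ij})$ is symmetric, all rates coincide.
\end{proof}

\subsection{Thin-film model}

If all $a_{ij}$ are positive, then (H2)' holds with $\kappa=0$ in every dimension, and the limit points in Theorem \ref{thm.weak} belong to $L^2(0,T;H^1(\T^d))$. Estimate \eqref{3.coerc} holds on all of $\overline\simplex$ with $c=\min_{i\neq j}a_{ij}$ and $C=\max_{i\neq j}a_{ij}$, by comparison with equal rates. Thus, the limit has the same entropy as the model of \cite{BaEh18} and a comparable entropy production. By Proposition \ref{prop.mf}, the two systems agree only if they consist of decoupled heat equations.

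\subsection{Size-exclusion model}

Let $d\ge 2$, and let particles of species $i$ jump to vacant sites at rate $d_i>0$, with no other exchanges. Then (H2)' holds, and $B\neq B^{\rm mf}$ at every point of $\simplex$ if $n\ge 2$. One consequence of \eqref{1.mf} is nevertheless exact. For $p_0=0$ and $p_i=e_1/d_i$, the function $c_1(\ell_p)_1$ has degree one. Hence, $w^p=\ell_p$ and $Bp=B^{\rm mf}p$, and strong solutions to \eqref{1.eq} satisfy
\begin{align*}
  \pa_t\sum_{i=1}^n\frac{u_i}{d_i} = \Delta\sum_{i=1}^nu_i.
\end{align*}
For equal rates, this is the heat equation used in \cite{Qua92}. For unequal rates, it is not a closed equation, and the relative entropy estimate \eqref{5.rei} takes its place.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Extension to external forces}\label{sec.ext}

In ion transport, species $i$ is driven by a force $E_i\in C^1(\T^d;\R^d)$. On the lattice, this corresponds to multiplying the rate of $b=\{y,y+e_k\}$ by $1+\ell_b/(2N)$, where $\ell_b=(\ell_{E(y/N)})_b$. Theorems \ref{thm.hl} and \ref{thm.weak} then hold for
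\begin{align*}
  \pa_t u_i = \diver\bigg(\sum_{j=0}^n B_{ij}(u)(\na\log u_j-E_j)\bigg),
\end{align*}
with the same matrix $B$. The proofs change in the following three places.

First, $W_b^N$ is replaced by $W_b^N-\ell_b$ in \eqref{4.evol}. Distinguishing the cases $|W_b^N|\ge|\ell_b|$ and $|W_b^N|<|\ell_b|$, we see that
\begin{align*}
  (W_b^N-\ell_b)N\na_b\log f\ge(W_b^N-\ell_b)W_b^N-CN^{-2}.
\end{align*}
Thus, \eqref{4.ent} holds with $(W_b^N-\ell_b)W_b^N$ in place of $(W_b^N)^2$, up to an error $O(N^{-2})$. This still implies \eqref{4.L2}. Tightness and Lemmas \ref{lem.word} and \ref{lem.le} follow as before.

Second, we define $J$ with $(W-\ell_E)_k$ in place of $W_k$, and $I$ with $(W-\ell_E)_kW_k$ in place of $W_k^2$. Then \eqref{4.bal} and \eqref{4.ei} are unchanged. Step 2 of Lemma \ref{lem.flux} now shows that $W-\ell_E$ is orthogonal to $\mathcal{E}_\rho$, while Steps 1 and 3 give $W-\ell_p\in\mathcal{E}_\rho$ with $p=\na\log U$. Hence, $W-\ell_E=w^{p-E}$, and \eqref{4.IJ} becomes $J=B(p-E)$ and $I=p:B(p-E)$. Under (H2)', both sides vanish where $U_0^\kappa=0$, since there $B=0$ and $c_bW_b=c_b(\ell_E)_b=0$.

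Third, the bounds by $CI$ become bounds by $C(I+C)$, which suffices on $\{|u-v|>\delta\}$. On the complement, the factor $q_j$ in the last sum of \eqref{5.R} becomes $q_j-E_j$, which is still bounded.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{appendix}
\section{Lower bound for the entropy}\label{sec.app}

\begin{lemma}\label{lem.app}
If $u^N(t)$ converges in law to $u(t)$, then
\begin{align*}
  \E\int_{\T^d}h(u(t))dx\le\liminf_{N\to\infty}H_N(t).
\end{align*}
\end{lemma}

\begin{proof}
Let $(\lambda^j)$ be a dense sequence in $C^0(\T^d;\simplex)$. Then $\int h(U)dx=\sup_j(U,\log\lambda^j)$ for $U\in\M$. Jensen's inequality in each cell gives $\sum_\eta\exp(N^d(u^N,\log\lambda^j))\le 1$. Therefore, $g=N^d\max_{j\le m}(u^N,\log\lambda^j)$ satisfies $\sum_\eta e^g\le m$. The Gibbs inequality $\sum_\eta f\log f\ge\E[g]-\log\sum_\eta e^g$ yields
\begin{align*}
  H_N(t)\ge\E\Big[\max_{j\le m}(u^N(t),\log\lambda^j)\Big]-N^{-d}\log m.
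\end{align*}
We let $N\to\infty$ and then $m\to\infty$, using monotone convergence.
\end{proof}
\end{appendix}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
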